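# Bers's extremal problem for big mapping classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\phi$ be a mapping class of a surface of infinite type. We prove that the infimum of the quasiconformal dilatation of $\phi$ over all complex structures is $\lambda(\phi)^2$, where $\lambda(\phi)$ is the supremum of the exponential growth rates of intersection numbers of curves under $\phi$. Structures of the first kind give the same infimum. In particular, $\phi$ is never quasiconformal if and only if $\lambda(\phi)=\infty$. This makes the Basmajian–Chandran trichotomy a purely topological classification.

## 1. Introduction

Let $\Sigma$ be a connected oriented surface of infinite type without boundary. A *curve* is an isotopy class of simple closed curves bounding neither a disc nor a once-punctured disc, and $i(\cdot,\cdot)$ is the geometric intersection number. A Riemann surface $\mathbb H/\Gamma$ is *of the first kind* if the limit set of $\Gamma$ is the whole circle. We abbreviate quasiconformal to qc.

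For an orientation-preserving mapping class $\phi$, define two numbers in $[1,\infty]$:
$$K(\phi)=\inf\{K:\ \phi\text{ has a $K$-qc representative for some complex structure on }\Sigma\},$$
$$\lambda(\phi)=\max\Big\{1,\ \sup_{a,b\text{ curves}}\ \limsup_{n\to\infty}\, i(\phi^na,b)^{1/n}\Big\}.$$

### Previous results

For surfaces of finite type, computing $K(\phi)$ is Bers's extremal problem. The work of Bers [Be] and Thurston [Th] gives $K(\phi)=\lambda(\phi)^2$.

In infinite type, Basmajian and Chandran [BC] consider the space $H(\Sigma)$ of marked convex hyperbolic structures and its subspaces $\mathcal C\subset\mathcal C'$ of geodesically complete and metrically complete structures. The space $\mathcal C$ consists of the structures of the first kind. Relative to such a space, they call $\phi$ *always*, *sometimes* or *never* qc if it has a qc representative for all, some but not all, or none of its structures.

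Their classification [BC, Theorem C] identifies the always qc classes relative to $\mathcal C$ as the finitely supported ones. It describes the other two types by whether a Teichmüller subspace is invariant, which is again an analytic condition. They decide the type in examples. Infinite multitwists are sometimes qc, by estimates of Matsuzaki [Mat]. Products of disjointly supported pseudo-Anosov maps with unbounded stretch factors are never qc.

The other realization theorems I know also concern special classes:

- Classes of finite order can be realized conformally (Afton–Calegari–Chen–Lyman [ACCL]).
- So can classes under which every curve wanders (Bestvina–Fanoni–Tao [BFT]).
- Affine examples come from Hooper's extension [Ho] of Thurston's construction.
- A class that scales a filling pair of measured laminations of finite Dirichlet integral by reciprocal factors can be realized affinely (Sagman–Šarić [SS, Corollary 1.14]).

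### New results

We solve the extremal problem with no hypothesis on $\Sigma$ or $\phi$.

**Theorem A.** *For every mapping class $\phi$ of $\Sigma$, we have $K(\phi)=\lambda(\phi)^2$. More precisely:*

1. *If $\phi$ has a $K$-qc representative for some complex structure, then $K\ge\lambda(\phi)^2$.*
2. *For every $K>\lambda(\phi)^2$ there is a complex structure of the first kind for which $\phi$ has a $K$-qc representative.*

Part (1) is a standard length–area estimate. Part (2) is the new result. It completes the classification of [BC].

**Corollary B.** *Relative to each of $\mathcal C$, $\mathcal C'$ and $H(\Sigma)$, the class $\phi$ is never qc if and only if $\lambda(\phi)=\infty$. Hence, relative to $\mathcal C$, it is*

- *always qc if and only if it is finitely supported [BC];*
- *sometimes qc if and only if it is not finitely supported and $\lambda(\phi)<\infty$;*
- *never qc if and only if $\lambda(\phi)=\infty$.*

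*The infimum of the Teichmüller translation lengths of $\phi$ on its invariant Teichmüller spaces in $\mathcal C$ is $\log\lambda(\phi)$.*

**Corollary C.**

1. *$K(\phi^k)=K(\phi)^{|k|}$ for $k\ne0$. In particular, if a nonzero power of $\phi$ preserves some Teichmüller space, then so does $\phi$.*
2. *If $\tilde\phi$ is a lift of $\phi$ to a finite cover, then $K(\tilde\phi)=K(\phi)$.*
3. *If $i(\phi^na,b)$ grows subexponentially for all curves $a,b$, then for each $\varepsilon>0$ the class $\phi$ is $(1+\varepsilon)$-qc on some surface of the first kind. This includes all tempered classes of [BFT], for which these sequences are bounded.*

The infimum need not be attained, as a Dehn twist shows, and we do not determine when it is. The criterion of Corollary B does not extend to all the smaller subspaces $\mathcal C_P$ of [BC], by their multitwist examples [BC, §10].

### Outline

Fix $r>\lambda(\phi)$. In §3 we place all curves in a $\phi$-invariant combinatorial position. In §4 we replace the curves by flat cylinders. This produces an open subset $Y\subset\Sigma$ with a complex structure on which $\phi$ acts by an $r^2$-qc map. In §§5–6 we fill the holes of $Y$ without increasing the dilatation. In §7 we enlarge the result to a surface of the first kind.

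## 2. Preliminaries

### 2.1. Proof of Theorem A(1)

Let $q$ be a $K$-qc representative, and let $A,B$ be embedded annuli with cores $a,b$. Let $\rho$ be the flat metric of height $1$ on $B$, extended by zero. Its area is $1/\operatorname{mod}B$.

Every core curve of $q^n(A)$ meets every core circle of $B$ at least $i(\phi^na,b)$ times, so its $\rho$-length is at least this number. By the definition of extremal length,
$$i(\phi^na,b)^2\operatorname{mod}B\le\frac1{\operatorname{mod}q^n(A)}\le\frac{K^n}{\operatorname{mod}A}.$$
Thus $\lambda(\phi)^2\le K$. ∎

### 2.2. Topological facts

Let $Z$ be a compact connected subsurface of an oriented surface $M$ without boundary, such that $\pi_1Z$ has nonabelian image in $\pi_1M$. Each boundary curve of $Z$ that is null-homotopic in $M$ bounds a unique closed disc, which meets $Z$ only in that curve. We call these discs the *holes* of $Z$.

The *hull* $\hat Z$ is the union of $Z$ and its holes. It is $\pi_1$-injective in $M$, and $Z\subset Z'$ implies $\hat Z\subset\hat Z'$.

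**(T)** *Two homotopic orientation-preserving smooth embeddings $Z\to M$ with nonabelian image on $\pi_1$ are ambiently isotopic.*

Indeed, the same boundary curves bound holes for both embeddings. Capping these gives homotopic $\pi_1$-injective embeddings, for which the statement is a standard consequence of the isotopy theorems in [Ep].

**Lemma 2.1.** *Let $X$ be a surface of infinite type, and let $U\subset X$ be a connected open subset such that $\pi_1U\to\pi_1X$ is an isomorphism. Then the inclusion is homotopic to an orientation-preserving homeomorphism.*

*Proof.* This is the usual straightening argument; compare [BS]. Give $X$ a hyperbolic metric of the first kind. Take a locally finite pants decomposition of $U$, allowing punctures. Each cuff is crossed essentially in $U$ by some curve. The same is true in $X$, since a bigon in $X$ would lie in $U$. So the cuffs straighten to disjoint closed geodesics.

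Exhaust $U$ by connected finite unions of pants, and straighten these. They have lifts forming an increasing sequence of convex subsets of $\mathbb H$ whose union is invariant under $\pi_1X$. Since $X$ is of the first kind, this convex union is dense, hence equal to $\mathbb H$.

It follows that every puncture of $U$ has become a cusp, and that the straightened pants form a locally finite decomposition of $X$ with the same gluing pattern. Mapping the pants to their straightenings gives the homeomorphism. ∎

### 2.3. Analytic facts

Let $d$ be the spherical metric on $\hat{\mathbb C}$. We use the measurable Riemann mapping theorem, with continuous dependence on the Beltrami coefficient, and the following facts.

**(Q1)** The $K$-qc embeddings of a connected Riemann surface into $\hat{\mathbb C}$ that send three given points to $0,1,\infty$ form a compact family under locally uniform convergence [LV, II.5].

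**(Q2)** Suppose holomorphic maps $u_j$ converge to the identity on a neighbourhood of a compact set $C\subset\hat{\mathbb C}$. Then for large $j$ there are diffeomorphisms $t_j$ of $\hat{\mathbb C}$ with $t_j=u_j$ on $C$ and $t_j\to\mathrm{id}$ in $C^1$. This follows by using a cutoff function.

**(Q3)** (Ioffe [Io], as corrected by Fortier Bourque [FB, §§1.1–1.2 and §3].) Let $U,U'$ be Riemann surfaces with finitely generated fundamental groups. Let $e:U\to U'$ be a nonconformal qc embedding of least dilatation in its homotopy class. Then $e$ is a Teichmüller embedding. In particular, it has a terminal quadratic differential $\psi$ on $U'$, which is nonzero, holomorphic and integrable, and $U'\setminus e(U)$ is a finite union of points and horizontal arcs of $\psi$. If $e'$ is another embedding of least dilatation in the class, then $e'e^{-1}$ is locally a horizontal translation for $\psi$. In particular, $e'e^{-1}$ is holomorphic and preserves $\psi$.

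Extremal embeddings need not be unique, but they are in the case we need.

**Lemma 2.2.** *Let $U$ be a connected Riemann surface with finitely generated fundamental group, and let $P\subset U$ be finite with $|P|\ge3$. Let $e:U\to\hat{\mathbb C}$ be a qc embedding, and consider the homotopy class of $e:U\setminus P\to\hat{\mathbb C}\setminus e(P)$.*

1. *Every qc embedding in this class extends to an embedding of $U$ that agrees with $e$ on $P$.*
2. *If $e$ is nonconformal and has least dilatation in the class, then it is the only such embedding, and $e(U)$ has full measure.*

*Proof.* Points are removable for qc embeddings. Loops about distinct points of $e(P)$ are nontrivial and pairwise nonhomotopic in $\hat{\mathbb C}\setminus e(P)$. This gives (1).

For (2), the differential $\psi$ of (Q3) is rational, with at worst simple poles, all in $e(P)$. Its divisor has degree $-4$, so it has a pole $e(p)$. If $e'$ is also extremal, then $\tau=e'e^{-1}$ fixes this pole and preserves $\psi$. In a local coordinate with $\psi=dz^2/z$ we get $\sqrt{\tau(z)}=\pm\sqrt z$. So $\tau$ is the identity near $e(p)$, hence on $e(U)$. The assertion about measure follows from (Q3). ∎

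## 3. An invariant arrangement of all curves

Let $\pi=\pi_1\Sigma$. Choose a lift $\tilde\phi$ of a representative of $\phi$ to the universal cover $\tilde\Sigma$, and define $\Phi\in\operatorname{Aut}\pi$ by $\tilde\phi\,a=\Phi(a)\,\tilde\phi$.

Let $\mathcal O$ be the countable set of *oriented* curves, and let $\mathcal L\subset\pi$ be the set of elements representing them. For $\mathcal F\subset\mathcal O$, let $\mathcal L(\mathcal F)$ be the set of elements representing members of $\mathcal F$.

Fix a locally finite pants decomposition of $\Sigma$. In this section a *hyperbolic structure* is one given by arbitrary Fenchel–Nielsen coordinates, with cusps at the punctures. It need not be complete. Such a structure $X$ identifies $\tilde\Sigma$ with a convex subset of $\mathbb H$, in which each $g\in\mathcal L$ has an oriented axis $A_g$. Distinct elements of $\mathcal L$ have distinct oriented axes.

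The cyclic order of the endpoints of the axes is independent of $X$ and is preserved by $\Phi$. In particular this holds for whether two axes cross, and for the sign of the crossing. Let $\mathcal L_g\ne\emptyset$ be the set of $h\in\mathcal L$ whose axes cross $A_g$.

For $h\in\mathcal L_g$, let $s_h$ be the position of the crossing along $A_g$, and let $\theta_h\in(-\pi,\pi)\setminus\{0\}$ be the oriented angle from $A_g$ to $A_h$. Define a total order on $\mathcal L_g$ by
$$h<^X_gk\iff s_h<s_k,\quad\text{or}\quad s_h=s_k\text{ and }\theta_h>\theta_k .$$

This order has a geometric meaning. Let $A_g^\varepsilon$ be the equidistant curve at distance $\varepsilon$ to the left of $A_g$. Then $A_h^\varepsilon$ crosses $A_g^\varepsilon$ once, at position
$$s_h-\varepsilon\tan(\theta_h/2)+O(\varepsilon^2).$$
Thus, for finite $\mathcal F$ and small $\varepsilon$, the lines $A_g^\varepsilon$ with $g\in\mathcal L(\mathcal F)$ project to transverse simple closed curves without triple points. Two of these lines meet exactly when the corresponding axes cross, and the crossings occur in the orders $<_g^X$.

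**Proposition 3.1.** *There are total orders $<_g$ on the sets $\mathcal L_g$ such that:*

1. *the family of orders is invariant under conjugation and under $\Phi$;*
2. *for every finite $\mathcal F\subset\mathcal O$ there is a hyperbolic structure $X$ such that $<_g$ and $<_g^X$ agree on $\mathcal L_g\cap\mathcal L(\mathcal F)$ for all $g\in\mathcal L(\mathcal F)$.*

The proof uses an elementary form of the idea in Brumfiel's fixed point theorem for the real spectrum [Br].

**Lemma 3.2.** *Partition $(0,\infty)^D$ into finitely many semialgebraic sets. For every continuous self-map $G$ of $(0,\infty)^D$ there is a point $x$ such that $x$ and $G(x)$ lie in the same set.*

*Proof.* Identify $(0,\infty)^D$ semialgebraically with the interior of a closed cube $Q$. Triangulate $Q$ so that $\partial Q$ and each set of the partition are unions of open simplices [BCR, Theorem 9.2.1].

Write $x=\sum_\sigma t_\sigma(x)b_\sigma$ in the coordinates of the barycentric subdivision, where $b_\sigma$ is the barycentre of $\sigma$. For $x\in\operatorname{int}Q$ put
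$$p(x)=\sum_{\sigma\not\subset\partial Q}t_\sigma(x)b_\sigma\Big/\sum_{\sigma\not\subset\partial Q}t_\sigma(x).$$
If $x$ lies in the open simplex $\tau$ of the original triangulation, then $t_\tau(x)>0$. So $p$ is continuous, and $p(x)$ lies in the same open simplex as $x$.

The image of $p$ lies in the compact subset of $\operatorname{int}Q$ on which $t_\sigma=0$ for all $\sigma\subset\partial Q$. Brouwer's theorem, applied on a slightly smaller cube, gives a point with $x=p(G(x))$. ∎

*Proof of Proposition 3.1.* A *triple* is $T=(g,h,k)$ with $h\neq k$ in $\mathcal L_g$. Let $\epsilon_X(T)=\pm1$ record whether $h<_g^Xk$. We claim that for any finite set of triples there is an $X$ with $\epsilon_X(T)=\epsilon_X(\Phi T)$ for all of them.

Choose a connected finite union of pants $A$ whose fundamental group contains all entries of these triples. Parametrize the structures on $A$ by $(0,\infty)^D$, using the exponentials of the lengths of all cuffs and of the twists about interior cuffs. The holonomy can be normalized so that its matrix entries are obtained from these coordinates by arithmetic operations and square roots. Hence the signs of our triples define a finite semialgebraic partition of $(0,\infty)^D$.

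Extend $x\in(0,\infty)^D$ to a structure $X(x)$ on $\Sigma$ by fixing all remaining coordinates. Let $G(x)$ be the restriction of $\phi^*X(x)$ to $A$. The map $G$ is continuous, and the sign of $T$ at $G(x)$ is $\epsilon_{X(x)}(\Phi T)$. Lemma 3.2 proves the claim.

Enumerate the triples, and choose $X_j$ as in the claim for the first $j$ of them. Pass to a subsequence along which each $\epsilon_{X_j}(T)$ is eventually constant. The limiting signs define total orders satisfying (1).

For (2), fix $\mathcal F$. If $A_h$ and $A_k$ are disjoint, the sign of $(g,h,k)$ is independent of the structure. The other triples in $\mathcal L(\mathcal F)$ are finite in number up to conjugation. Indeed, there are finitely many crossing pairs $(g,h)$ up to conjugation. Given such a pair, $\mathcal L_g\cap\mathcal L(\mathcal F)$ consists of finitely many orbits under conjugation by $\langle g\rangle$, and each orbit contains only finitely many $k$ with $A_k\cap A_h\neq\emptyset$. So $X=X_j$ satisfies (2) for large $j$. ∎

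## 4. A surface made of cylinders

Assume $\lambda(\phi)<\infty$ and fix $r>\lambda(\phi)$. The next lemma is a version of Rota's renorming argument [Ro].

**Lemma 4.1.** *There is a function $w:\mathcal O\to(0,\infty)$ such that, for all $c\in\mathcal O$,*
$$r^{-1}\le\frac{w(\phi c)}{w(c)}\le r,\qquad L(c):=\sum_{c'\in\mathcal O}w(c')\,i(c,c')<\infty .$$

*Proof.* Write $\mathcal O=\{a_1,a_2,\dots\}$. Since $r>\lambda(\phi)$ and $i(\phi^{-n}a,b)=i(\phi^nb,a)$, the numbers
$$M_{jk}=\sum_{n\in\mathbb Z}r^{-|n|}\,i(\phi^na_j,a_k)$$
are finite. Put
$$\varepsilon_j=\frac{2^{-j}}{1+\max_{k\le j}M_{jk}},\qquad w(c)=\sum_{(j,n):\ \phi^na_j=c}\varepsilon_j\,r^{-|n|}.$$
Then $0<w(c)<\infty$. Replacing $n$ by $n+1$ gives the first assertion. Finally, $L(a_k)=\sum_j\varepsilon_jM_{jk}<\infty$. ∎

**Proposition 4.2.** *There are compact connected smooth subsurfaces $Y_n\subset\Sigma$ with $Y_n\subset\operatorname{int}Y_{n+1}$, a complex structure on $Y=\bigcup Y_n$, and an $r^2$-qc homeomorphism $f:Y\to Y$, such that:*

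1. *$\pi_1Y\to\pi$ is onto, and $\pi_1Y_1$ has nonabelian image;*
2. *$f$ and $\phi|_Y$ are homotopic as maps $Y\to\Sigma$.*

*The complex structure is compatible with the orientation and smooth structure of $\Sigma$.*

*Proof.* As in Thurston's construction [Th], we assign a rectangle to each crossing. Here we use all curves at once. For $g\in\mathcal L$, write $w(g)$ and $L(g)$ for the values on the curve that $g$ represents.

*Step 1: strips.* Fix $g\in\mathcal L$ and $h_0\in\mathcal L_g$, and put $h_n=g^nh_0g^{-n}$. By Proposition 3.1(2), the order intervals $[h_n,h_{n+1})$ partition $\mathcal L_g$. Each contains exactly one element of every $\langle g\rangle$-orbit, so it has total weight $L(g)$. Define
$$x_g(h)=\sum_{h_0\le_gk<_gh}w(k)\ -\sum_{h\le_gk<_gh_0}w(k),\qquad I_{g,h}=\big(x_g(h),\,x_g(h)+w(h)\big).$$
These intervals are disjoint and occur in the order $<_g$. Their union has full measure in $\mathbb R$, since those lying in $[nL(g),(n+1)L(g)]$ have total length $L(g)$. Changing $h_0$ only translates the configuration. Let $B_g=\mathbb R\times(0,w(g))$.

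*Step 2: gluing.* Whenever $h$ crosses $g$ from right to left, glue $I_{g,h}\times(0,w(g))\subset B_g$ to $I_{h,g}\times(0,w(h))\subset B_h$ by the rotation
$$(x,y)\mapsto\big(x_h(g)+y,\ w(h)-x+x_g(h)\big).$$
Call the result $\tilde Y$. Each point lies in at most two strips. A sequence approaching a side of a glued rectangle that is interior to $B_g$ tends to the boundary of $B_h$, and conversely. Hence $\tilde Y$ is Hausdorff, and it is a Riemann surface.

An element $a\in\pi$ acts by the translations $B_g\to B_{aga^{-1}}$ taking $I_{g,h}$ to $I_{aga^{-1},aha^{-1}}$. The stabilizer $\langle g\rangle$ of $B_g$ acts on it by translations through multiples of $L(g)$. Distinct strips in one orbit are disjoint, because our curves are simple.

Thus $\tilde Y\to Y:=\tilde Y/\pi$ is a covering map. The space $Y$ is a union of open flat cylinders, one for each $c\in\mathcal O$, with any two glued along finitely many rectangles. It is Hausdorff for the same reason as $\tilde Y$.

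*Step 3: the map.* Map each $I_{g,h}$ onto $I_{\Phi g,\Phi h}$ by the increasing affine map. By Proposition 3.1(1), this gives an increasing bijection between two subsets of $\mathbb R$ of full measure. Its slopes lie in $[r^{-1},r]$. It therefore extends to an $r$-bi-Lipschitz homeomorphism $u_g$ of $\mathbb R$. Define
$$\tilde f:B_g\to B_{\Phi g},\qquad\tilde f(x,y)=\Big(u_g(x),\ \frac{w(\Phi g)}{w(g)}\,y\Big).$$
These maps are $r^2$-qc, and they agree on the glued rectangles. They define a homeomorphism of $\tilde Y$ with $\tilde fa=\Phi(a)\tilde f$, which descends to an $r^2$-qc homeomorphism $f$ of $Y$.

*Step 4: the embedding.* Choose increasing finite sets $\mathcal F_n$ with union $\mathcal O$, such that the curves of $\mathcal F_n$ are nonperipheral in, and fill, a connected finite union of pants $\Sigma_n$. Arrange that the $\Sigma_n$ increase and exhaust $\Sigma$. The axes of the elements of $\mathcal L(\mathcal F_n)\cap\pi_1\Sigma_n$ have connected union. It follows that $\tilde Y$ is connected.

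Let $Y_n\subset Y$ be the union, over $c\in\mathcal F_n$, of the closed subcylinders
$$\tfrac{1}{n+2}\,w(c)\le y\le\tfrac{n+1}{n+2}\,w(c),$$
with corners slightly rounded. These compact connected surfaces exhaust $Y$, and $Y_n\subset\operatorname{int}Y_{n+1}$.

The preimage $\tilde Y_n\subset\tilde Y$ is a regular neighbourhood of the graph formed by the midlines of the strips $B_g$ with $g\in\mathcal L(\mathcal F_n)$. By Proposition 3.1(2), this ribbon graph is equivariantly isomorphic to the union of the corresponding lines $A_g^\varepsilon$ for some hyperbolic structure. We obtain an orientation-preserving smooth embedding $e_n:Y_n\to\Sigma$ covered by a $\pi$-equivariant map $\tilde Y_n\to\tilde\Sigma$.

Since $\tilde\Sigma$ is contractible, any two such equivariant maps are equivariantly homotopic. So $e_{n+1}|_{Y_n}$ is homotopic to $e_n$. By (T), we may inductively change $e_{n+1}$ by an ambient isotopy so that it extends $e_n$. The equivariant lifts then agree too, because a nonabelian subgroup of the free group $\pi$ has trivial centralizer.

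We obtain an open embedding $e:Y\to\Sigma$ with an equivariant lift $\tilde e:\tilde Y\to\tilde\Sigma$. Use $e$ to identify $Y$ with its image. Connectedness of $\tilde Y$ and the choice of $\mathcal F_1$ give (1). The maps $\tilde e\tilde f$ and $\tilde\phi\tilde e$ are both $\Phi$-equivariant, so they are equivariantly homotopic. This gives (2). ∎

## 5. Approximating conformal embeddings of a planar domain

Let $S$ be a smooth oriented sphere. Let $V_n\subset S$ be compact connected smooth subsurfaces with $V_n\subset\operatorname{int}V_{n+1}$, and give $V=\bigcup V_n$ a compatible complex structure.

Fix three points in $\operatorname{int}V_1$. A map to $\hat{\mathbb C}$ is *normalized* if it sends them to $0,1,\infty$. Let $\mathcal E_n$ be the space of normalized conformal embeddings $\operatorname{int}V_n\to\hat{\mathbb C}$. It is compact by (Q1).

**Lemma 5.1.** *For every $m$ and $\varepsilon>0$, the following holds for all sufficiently large $n$. For every $N\ge n$ there is a continuous map $R:\mathcal E_n\to\mathcal E_N$ such that $d(R\iota,\iota)<\varepsilon$ on $V_m$ for all $\iota\in\mathcal E_n$.*

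*Proof.* If $V=S$, then $\mathcal E_n$ is a point for large $n$. So assume $V\ne S$.

*Choices.* Choose $\delta>0$ such that every $(1+\delta)^2$-qc homeomorphism of $\hat{\mathbb C}$ fixing $0,1,\infty$ moves points by less than $\varepsilon/3$.

Choose a $(1+\delta)$-qc diffeomorphism $\beta\ne\mathrm{id}$ of $V$, supported in a small disc in $\operatorname{int}V_1$ that misses the three points. Take it so close to the identity that $d(\iota\beta,\iota)<\varepsilon/3$ on $V_m$ for all $\iota\in\mathcal E_{m+1}$. Its purpose is to make the extremal map below nonconformal.

Choose a finite set $P\subset\operatorname{int}V_m$, containing the three points, that is dense enough for the following to hold.

- **(a)** There are no $\iota,\iota'\in\mathcal E_{m+1}$ with $\iota'=\iota\beta$ on $P$.
- **(b)** Two normalized $(1+\delta)^2$-qc embeddings of $\operatorname{int}V_{m+1}$ that agree on $P$ are within $\varepsilon/3$ on $V_m$.

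Condition (b) follows from equicontinuity. If (a) failed for arbitrarily dense sets, compactness would give $\iota'=\iota\beta$ on all of $V_m$. Then $\beta$ would be holomorphic on $\operatorname{int}V_m$, hence the identity.

For all large $n>m+1$ we also have:

- **(c)** For every $\iota\in\mathcal E_n$ there are a conformal embedding $\kappa:V\to\hat{\mathbb C}$ and a $(1+\delta)$-qc homeomorphism $t$ of $\hat{\mathbb C}$ with $t\kappa=\iota$ on $V_m$.

Otherwise, a sequence of counterexamples $\iota_j\in\mathcal E_{n_j}$ with $n_j\to\infty$ has a subsequence converging to a conformal embedding $\kappa$ of $V$. Applying (Q2) to $\iota_j\kappa^{-1}$ near $\kappa(V_m)$ gives a contradiction.

*Definition of $R$.* Fix such an $n$, and let $N\ge n$ and $U=\operatorname{int}V_N$. Let $\iota\in\mathcal E_n$.

Any embedding $U\to\hat{\mathbb C}$ extending $\iota\beta|_{V_m}$ maps the part of $U$ in each complementary disc of $V_m$ into the corresponding complementary disc of $\iota(V_m)$. The latter discs miss $\iota\beta(P)$. So all such embeddings determine one homotopy class of maps
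$$U\setminus P\to\hat{\mathbb C}\setminus\iota\beta(P).$$
Let $\mathcal Q(\iota)$ be the set of qc embeddings in this class. It contains the $(1+\delta)^2$-qc map $t\kappa\beta|_U$, with $t,\kappa$ from (c). By Lemma 2.2(1), its members extend over $P$ and agree there with $\iota\beta$.

By (Q1), $\mathcal Q(\iota)$ has a member $e_\iota$ of least dilatation. By (a), this member is not conformal. By Lemma 2.2(2), it is unique and its image has full measure. Hence there is a unique qc homeomorphism $v_\iota$ of $\hat{\mathbb C}$ fixing $0,1,\infty$ such that $v_\iota e_\iota$ is conformal. Its dilatation is at most $(1+\delta)^2$.

Put $R\iota=v_\iota e_\iota\in\mathcal E_N$. On $V_m$ we have
$$d(R\iota,\iota)\le d(v_\iota e_\iota,e_\iota)+d(e_\iota,\iota\beta)+d(\iota\beta,\iota)<\varepsilon .$$

*Continuity.* Let $\iota_j\to\iota$. By (Q2), there are diffeomorphisms $t_j\to\mathrm{id}$ in $C^1$ with $\iota_j=t_j\iota$ on $V_m$. Then $\mathcal Q(\iota_j)=t_j\mathcal Q(\iota)$, so $t_j^{-1}e_{\iota_j}$ is a minimizing sequence for the dilatation in $\mathcal Q(\iota)$. By compactness and uniqueness, $e_{\iota_j}\to e_\iota$.

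Any subsequential limit $v$ of the $v_{\iota_j}$ fixes $0,1,\infty$ and makes $ve_\iota$ conformal, so $v=v_\iota$. Thus $R\iota_j\to R\iota$. ∎

## 6. Filling the holes

Maskit [Mas] showed that a plane domain can be re-embedded so that its conformal automorphisms extend to Möbius transformations. The following is an analogue for a single qc map, with no loss in the dilatation.

**Theorem 6.1.** *Let $M$ be a smooth oriented surface without boundary. Let $Y_n\subset M$ be compact connected smooth subsurfaces with $Y_n\subset\operatorname{int}Y_{n+1}$, such that $\pi_1Y_1$ has nonabelian image and $M=\bigcup\hat Y_n$. Give $Y=\bigcup Y_n$ a compatible complex structure. Let $f:Y\to Y$ be a $K$-qc homeomorphism such that a loop in $Y$ is null-homotopic in $M$ if and only if its image is.*

*Then $Y$ embeds conformally in a Riemann surface $X$ to which $f$ extends as a $K$-qc homeomorphism $F:X\to X$. Moreover, there is an orientation-preserving homeomorphism $M\to X$ whose restriction to $Y$ is homotopic to the inclusion.*

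*Proof.* Call the given complex structure on $Y$ *standard*.

**Step 1: reduction to spheres.** A hole of $Y_{n+1}$ either lies in a hole of $Y_n$ or is disjoint from $\hat Y_n$. Let $\{D_i\}$ consist of the holes of $Y_1$ and, for each $n$, the holes of $Y_{n+1}$ disjoint from $\hat Y_n$. This is a locally finite family of disjoint closed discs with boundaries in $Y$.

Let $J_n=\{i:D_i\subset\hat Y_n\}$. This set is finite, and the other discs miss $\hat Y_n$. By induction,
$$\hat Y_n=Y_n\cup\bigcup_{i\in J_n}D_i .$$
Also $\partial D_i\subset Y_n$ for $i\in J_n$.

Embed an annular neighbourhood of $\partial D_i$ conformally in $\hat{\mathbb C}$. Use this embedding to cap off $D_i$ by the closed Jordan domain $C_i$ on the other side of $\partial D_i$. We get a smooth sphere $S_i=D_i\cup C_i$ and a complex structure on the open set $V^i=(Y\cap D_i)\cup C_i$.

If $i\in J_m$, the sets $V_n^i=(Y_n\cap D_i)\cup C_i$, for $n\ge m+1$, exhaust $V^i$ as in §5. Normalize at three fixed interior points of $C_i$, and write $\mathcal E_n^i$ for the spaces of §5.

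A measurable conformal structure $\sigma$ of bounded distortion on $D_i$, together with the given structure on $C_i$, has a normalized uniformizing map $z_i^\sigma:S_i\to\hat{\mathbb C}$.

**Step 2: an approximate solution.** Fix $m$. Choose $n>m+1$ so that Lemma 5.1 applies to $V^i_{m+1}$ with $\varepsilon=1/m$, for all $i\in J_m$. Then choose $N\ge n$ with $f(Y_N)\supset Y_n$. We obtain continuous maps
$$R_i:\mathcal E_n^i\to\mathcal E_{N+1}^i\qquad(i\in J_m).$$

We can extend $(R_i\iota)|_{V_N^i}$ to a diffeomorphism $\bar R_i\iota:S_i\to\hat{\mathbb C}$ that depends continuously on $\iota$ in the $C^\infty$ topology. Indeed, restriction from orientation-preserving diffeomorphisms $S_i\to\hat{\mathbb C}$ to orientation-preserving embeddings of $V_N^i$ is a surjective fibre bundle [Pa]. Its fibre is a product of diffeomorphism groups of discs relative to the boundary, so it is contractible [Sm]. The base is metrizable, so the bundle has a section.

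By hypothesis, $f$ takes the boundaries of the holes of $Y_N$ to the boundaries of the holes of $f(Y_N)$. It is qc near these curves. Hence $f|_{Y_N}$ extends to a homeomorphism
$$f_m:\hat Y_N\to\widehat{f(Y_N)}$$
that is qc with respect to smooth conformal structures [LV, II.8]. We need no bound on its dilatation.

Fix a smooth conformal structure $\sigma_0$ on $M$ that is standard on $Y_N\cup f(Y_N)$. Let $\mathcal B$ be the set of measurable conformal structures of bounded distortion on $\hat Y_N$ that are standard on $Y_N$. Beltrami coefficients relative to $\sigma_0$ identify $\mathcal B$ with the open unit ball of an $L^\infty$ space.

For $\sigma\in\mathcal B$, define $\sigma'$ on $\widehat{f(Y_N)}$ to be standard on $f(Y_N)$ and equal to $(f_m)_*\sigma$ on the holes. Then
$$f_m\ \text{ is $K$-qc from $\sigma$ to $\sigma'$,}\tag{1}$$
since it equals $f$ on $Y_N$ and is conformal on the holes. The structure $\sigma'$ is standard on $Y_n$. So, for $i\in J_m$, the map $z_i^{\sigma'}$ restricts to an element of $\mathcal E_n^i$, which depends continuously on $\sigma$.

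Define $\Theta(\sigma)\in\mathcal B$ as follows. On $D_i$, for $i\in J_m$, it is the pullback of the structure of $\hat{\mathbb C}$ by $\bar R_i(z_i^{\sigma'})$. Elsewhere it is $\sigma_0$.

The map $\Theta$ is continuous and factors through the compact space $\prod_{i\in J_m}\mathcal E_n^i$. So its image lies in a compact convex subset of $\mathcal B$. By Schauder's theorem it has a fixed point $\sigma_m$. For this point $z_i^{\sigma_m}=\bar R_i(z_i^{\sigma_m'})$, and therefore
$$d\big(z_i^{\sigma_m},z_i^{\sigma_m'}\big)<1/m\quad\text{on }V_{m+1}^i,\qquad i\in J_m.\tag{2}$$
Both $\sigma_m$ and $\sigma_m'$ are standard on $Y_{m+1}$, and $f_m=f$ there.

**Step 3: the surface.** By (Q1), (2) and a diagonal argument, we may pass to a subsequence such that, for every $i$, both $z_i^{\sigma_m}$ and $z_i^{\sigma_m'}$ converge locally uniformly to the *same* conformal embedding $\iota_i:V^i\to\hat{\mathbb C}$.

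Let $\Omega_i=\hat{\mathbb C}\setminus\iota_i(\operatorname{int}C_i)$, a closed Jordan domain. Form $X$ from $M$ by replacing each $D_i$ with $\Omega_i$, glued along $\partial D_i$ by $\iota_i$. Since $\iota_i$ is conformal near $\partial D_i$, this is a Riemann surface. It contains $Y$, with $Y\cap D_i$ included by $\iota_i$.

Extending the identity across the discs gives a homeomorphism $M\to X$. Its restriction to $Y$ is homotopic to the inclusion, because each $\Omega_i$ is a disc. In particular $X$ is hyperbolic. Let $X_j\subset X$ be the compact subsurface corresponding to $\hat Y_j$.

**Step 4: the map.** By (Q2), for each $i$ and all large $m$ there are diffeomorphisms $t_{i,m}$ of $\hat{\mathbb C}$ with $t_{i,m}z_i^{\sigma_m}=\iota_i$ on $C_i$, such that $t_{i,m}\to\mathrm{id}$ in $C^1$ as $m\to\infty$.

For fixed $j$ and large $m$, define $g_m:\hat Y_j\to X_j$ to be $t_{i,m}z_i^{\sigma_m}$ on each $D_i$ and the identity elsewhere. The formula does not depend on $j$. The map $g_m$ is a $(1+o(1))$-qc homeomorphism with respect to $\sigma_m$, and $g_m(y)\to y$ for $y\in Y\cap\hat Y_j$. Define $g_m'$ in the same way from $\sigma_m'$.

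Given $j$, choose $j'$ with $f(Y_j)\subset Y_{j'}$. For large $m$ we have $f_m(\hat Y_j)=\widehat{f(Y_j)}\subset\hat Y_{j'}$. By (1),
$$F_m=g_m'\,f_m\,g_m^{-1}:X_j\to X_{j'}$$
is a $(K+o(1))$-qc embedding. These maps take values in a fixed compact subset of a hyperbolic surface, so they form a normal family on $\operatorname{int}X_j$. A diagonal subsequence converges locally uniformly to a map $F:X\to X$.

For $y\in Y$ we have $F_m(g_m(y))=g_m'(f(y))\to f(y)$. Thus $F|_Y=f$. In particular $F$ is nonconstant, so it is a $K$-qc embedding.

It remains to show that $F$ is onto. Its image contains $Y$. The Jordan curve $f^{-1}(\partial D_i)$ is null-homotopic, so it bounds a disc in $X$. The image of this disc under $F$ is the unique disc bounded by $\partial D_i$, namely $\Omega_i$. Since $X=Y\cup\bigcup_i\Omega_i$, the proof is complete. ∎

## 7. Proofs of the main results

**Lemma 7.1.** *Let $X$ be a Riemann surface with nonabelian fundamental group, and let $F:X\to X$ be a $K$-qc homeomorphism. Then $X$ is an open subset of a Riemann surface $X^*$ of the first kind such that $\pi_1X\to\pi_1X^*$ is an isomorphism and $F$ extends to a $K$-qc homeomorphism of $X^*$.*

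*Proof.* Suppose $X=\mathbb H/\Gamma$ is not of the first kind, and let $\Lambda$ be the limit set. Along each component $I$ of $\partial\mathbb H\setminus\Lambda$, attach to $\mathbb H$ a *separate* copy $\mathbb H_I^-$ of the lower half-plane. The result $W$ is a simply connected Riemann surface, with the sets $\mathbb H\cup I\cup\mathbb H_I^-$ as charts.

The group $\Gamma$ acts on $W$. The action is free and properly discontinuous, because the natural map $W\to\hat{\mathbb C}\setminus\Lambda$ is equivariant. So $X^+=W/\Gamma$ properly contains $X$ and has the same fundamental group.

A lift $\tilde F$ of $F$ extends by reflection to a $K$-qc homeomorphism of $\hat{\mathbb C}$ normalizing $\Gamma$. Letting it send $\mathbb H_I^-$ to $\mathbb H^-_{\tilde F(I)}$ gives a $K$-qc homeomorphism of $W$. This descends to an extension of $F$ to $X^+$.

Iterate this operation over the countable ordinals, taking increasing unions at limit ordinals. Each stage has the same fundamental group and carries a $K$-qc homeomorphism extending the earlier ones. By the Schwarz–Pick lemma, the hyperbolic length of a fixed nonzero tangent vector of $X$ strictly decreases along the process. There is no strictly decreasing $\omega_1$-sequence of real numbers. So the process stops at a countable ordinal, and the last surface is of the first kind. ∎

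**Proof of Theorem A(2).** Put $r=\sqrt K$, and take $Y_n$, $Y$ and $f$ from Proposition 4.2. The set $M=\bigcup\hat Y_n$ is open in $\Sigma$. The map $\pi_1M\to\pi$ is injective because hulls are $\pi_1$-injective, and it is onto by Proposition 4.2(1).

By Proposition 4.2(2), a loop in $Y$ is null-homotopic in $M$ exactly when its image under $f$ is. So Theorem 6.1 and Lemma 7.1 apply. They give Riemann surfaces $Y\subset X\subset X^*$, with $X^*$ of the first kind, and a $K$-qc homeomorphism $F$ of $X^*$ extending $f$.

Apply Lemma 2.1 to $M\subset\Sigma$ and to $X\subset X^*$, and compose with the homeomorphism $M\to X$ of Theorem 6.1. This gives an orientation-preserving homeomorphism $\chi:\Sigma\to X^*$ whose restriction to $Y$ is homotopic to the inclusion. As maps $Y\to X^*$,
$$F\chi\simeq f\simeq\chi f\simeq\chi\phi .$$
Since $\pi_1Y\to\pi$ is onto and $X^*$ is aspherical, $F\chi$ and $\chi\phi$ are homotopic on all of $\Sigma$. They are therefore isotopic [Ep]. Thus $\phi$ has a $K$-qc representative for the structure $(X^*,\chi)$. ∎

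**Proof of Corollary B.** Every point of $H(\Sigma)$ determines a complex structure on $\Sigma$. If $\lambda(\phi)=\infty$, Theorem A(1) shows that $\phi$ is qc for none of them. If $\lambda(\phi)<\infty$, Theorem A(2) gives a point of $\mathcal C\subset\mathcal C'\subset H(\Sigma)$ for which it is qc. The trichotomy follows from this and the description of always qc classes in [BC].

The Teichmüller distance from $X\in\mathcal C$ to $\phi X$ is half the logarithm of the least dilatation of $\phi$ on $X$. This gives the last assertion. ∎

**Proof of Corollary C.** Symmetry of the intersection number gives $\lambda(\phi^{-1})=\lambda(\phi)$. For $k>0$, writing $i(\phi^{kn+j}a,b)=i(\phi^{kn}(\phi^ja),b)$ with $0\le j<k$ gives $\lambda(\phi^k)=\lambda(\phi)^k$. So (1) follows from Theorem A.

For (2), lifting qc maps gives $K(\tilde\phi)\le K(\phi)$. In a cover of degree $D$, the full preimages of $\phi^na$ and $b$ have intersection number $D\,i(\phi^na,b)$. Hence $\lambda(\phi)\le\lambda(\tilde\phi)$, and Theorem A gives the reverse inequality.

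Part (3) is the case $\lambda(\phi)=1$ of Theorem A(2). ∎

## References

- **[ACCL]** S. Afton, D. Calegari, L. Chen, R. A. Lyman, *Nielsen realization for infinite-type surfaces*, Proc. Amer. Math. Soc. 149 (2021).
- **[BC]** A. Basmajian, Y. Chandran, *A Bers type classification of big mapping classes*, arXiv:2410.05606.
- **[BS]** A. Basmajian, D. Šarić, *Geodesically complete hyperbolic structures*, Math. Proc. Cambridge Philos. Soc. 166 (2019).
- **[Be]** L. Bers, *An extremal problem for quasiconformal mappings and a theorem by Thurston*, Acta Math. 141 (1978).
- **[BFT]** M. Bestvina, F. Fanoni, J. Tao, *Towards Nielsen–Thurston classification for surfaces of infinite type: well-tempered homeomorphisms*, arXiv:2303.12413.
- **[BCR]** J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- **[Br]** G. W. Brumfiel, *A Hopf fixed point theorem for semi-algebraic maps*, in Lecture Notes in Math. 1524, Springer, 1992.
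- **[Ep]** D. B. A. Epstein, *Curves on 2-manifolds and isotopies*, Acta Math. 115 (1966).
- **[FB]** M. Fortier Bourque, *The holomorphic couch theorem*, Invent. Math. 212 (2018); arXiv:1503.05473.
- **[Ho]** W. P. Hooper, *The invariant measures of some infinite interval exchange maps*, Geom. Topol. 19 (2015).
- **[Io]** M. S. Ioffe, *Extremal quasiconformal imbeddings of Riemann surfaces*, Siberian Math. J. 16 (1975), 398–411.
- **[LV]** O. Lehto, K. I. Virtanen, *Quasiconformal Mappings in the Plane*, 2nd ed., Springer, 1973.
- **[Mas]** B. Maskit, *The conformal group of a plane domain*, Amer. J. Math. 90 (1968).
- **[Mat]** K. Matsuzaki, *The infinite direct product of Dehn twists acting on infinite dimensional Teichmüller spaces*, Kodai Math. J. 26 (2003).
- **[Pa]** R. S. Palais, *Local triviality of the restriction map for embeddings*, Comment. Math. Helv. 34 (1960).
- **[Ro]** G.-C. Rota, *On models for linear operators*, Comm. Pure Appl. Math. 13 (1960).
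- **[SS]** N. Sagman, D. Šarić, *Holomorphic realizations of pairs of foliations on Riemann surfaces*, arXiv:2609.12217.
- **[Sm]** S. Smale, *Diffeomorphisms of the 2-sphere*, Proc. Amer. Math. Soc. 10 (1959).
- **[Th]** W. P. Thurston, *On the geometry and dynamics of diffeomorphisms of surfaces*, Bull. Amer. Math. Soc. 19 (1988).
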